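\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\U}{\mathbf U}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fP}{\mathfrak P}
\newcommand{\sH}{\mathscr H}
\newcommand{\sV}{\mathscr V}
\newcommand{\ba}{\mathbf a}
\newcommand{\syn}{\mathrm{syn}}
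\newcommand{\et}{\mathrm{\acute et}}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}{Lemma}[section]

\title[Non-triviality of special cycles]{Non-triviality of Special Cycles on Unitary Shimura Varieties: Mazur's Conjecture at Inert Steinberg Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ and $\Sigma$ be conjugate self-dual cuspidal representations of $\GL_3$ and $\GL_2$ of minimal cohomological weight over a CM field of degree greater than two. Suppose that $\Sigma$ is Steinberg and $\Pi$ is ordinary at an inert prime above $p$. If $L(\frac12,\Pi\times\Sigma)\neq0$, we prove that the $p$-adic Abel--Jacobi classes of the Gan--Gross--Prasad cycles on the Shimura threefold for $\U(2,1)\times\U(1,1)$ are non-zero for all but finitely many characters of any anticyclotomic $\Z_p$-extension ramified only at that prime. This is the analogue for these cycles of Mazur's conjecture on Heegner points. The proof combines a rigid analytic Gross--Zagier formula for the threefold with a comparison of component group invariants and $p$-adic cycle classes that is uniform in the ramification of the base field.
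\end{abstract}

\maketitle

\section{Introduction}

\subsection{Special cycles in anticyclotomic towers}
A unitary Shimura curve maps diagonally to its product with a Picard modular surface. The components of its Hecke translates are the one-cycles of the arithmetic Gan--Gross--Prasad conjecture \cite{GGP}, and they are defined over anticyclotomic extensions of the reflex field. Jetchev \cite{Jet} and Boumasmoud, Brooks and Jetchev \cite{BBJ} proved distribution relations for these cycles in order to make them into an Euler system. Rank one theorems for Selmer groups have since been obtained from them, and from their analogues for $\U(n)\times\U(n+1)$, by Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} and by Lai and Skinner \cite{LS}. These theorems assume that a $p$-adic Abel--Jacobi class is non-zero. The distribution relations give no information on whether this ever happens for a given automorphic representation.

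For Heegner points, the corresponding non-triviality is Mazur's conjecture, proved by Cornut \cite{Cor} and Vatsal \cite{Vat}. Their arguments use the fact that a Heegner point reduces to a single supersingular point. A special curve produces instead a sum over an orbit of $\mathbf{SU}(2)$, whose terms may cancel. For a prescribed representation, the general criterion that we know of is the $p$-adic Gross--Zagier formula of Disegni and Zhang \cite{DZ}, which requires a non-zero derivative of a $p$-adic $L$-function at a split prime.

Here we deduce the analogue of Mazur's conjecture from the non-vanishing of one classical central \emph{value}. The model is the rigid analytic Gross--Zagier formula of Bertolini and Darmon \cite{BD}, which detects Heegner points of conductor $p^m$, for $p$ inert, in the component groups of an elliptic curve with multiplicative reduction at $p$. The main result is Theorem~\ref{thmC}, and Theorems~\ref{thmA} and~\ref{thmB} are its two ingredients.

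Let $F\neq\Q$ be a totally real field and $E/F$ a CM extension. Let $p$ be an odd prime unramified in $E$, and fix $\mathbb C\cong\overline\Q_p$. Let $\tau\mid p$ be a place of $F$ that is \emph{inert} in $E$, let $q$ be the size of its residue field, and let $w$ be the place of $E$ above it. Choose $\varpi\in\cO_F$ which is a uniformizer at $\tau$ and a unit at the other places above $p$. The valuation $v$ is normalized by $v(p)=1$.

Let $\Pi$ and $\Sigma$ be cuspidal representations of $\GL_3(\A_E)$ and $\GL_2(\A_E)$ that are conjugate self-dual and cohomological for the trivial coefficient system. We make three assumptions.
\begin{itemize}
\item[(H1)] $\Sigma_w$ is the Steinberg representation. All other components of $\Pi$ and $\Sigma$ above $p$ are unramified.
\item[(H2)] $\Pi$ is ordinary at $w$. That is, its Satake parameters can be written $\{\alpha,1,\alpha^{-1}\}$ with $\beta=q^2\alpha$ a $p$-adic unit. We put $\beta'=q^4/\beta$.
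\item[(H3)] $L(\frac12,\Pi\times\Sigma)\neq0$.
\end{itemize}
Let $\Phi/\Q_p$ be a large enough finite extension, with ring of integers $\cO$.

By the Gan--Gross--Prasad conjecture, which is a theorem in this case, (H3) provides $\cO$-valued forms $\varphi$ and $\sigma$ on definite unitary groups in three and two variables whose period $P(\varphi,\sigma)$ is non-zero. Changing the Hermitian spaces at $\tau$ and at one real place gives spaces $W\subset V$ of signatures $(1,1)$ and $(2,1)$. These define a projective surface $X$ with good reduction at $w$ and a projective curve $Y$ with Iwahori level at $\tau$. The details are in Section~\ref{sec:prelim}.

Fix an anticyclotomic $\Z_p$-extension $E_\infty=\bigcup E_n$ of $E$ that is unramified outside $w$, with $[E_n:E]=p^n$ and Galois group $\Gamma$. The inertia group at $w$ has some index $p^a$. We only consider $n\geq a$, and put $e_n=p^{n-a}$.

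\subsection{A rigid analytic Gross--Zagier formula}
Let $L_0$ be a finite unramified extension of $E_w$ over which the integral models of $X$ and $Y$ are defined, and let $L/L_0$ be totally ramified of degree $e$. The form $\sigma$ is a function on the set $S$ of supersingular points of $Y$. In the regular model of $Y$ over $\cO_L$, each $s\in S$ is replaced by a chain of lines $Y_{s,1},\dots,Y_{s,e-1}$. The form $\varphi$ defines a combination $D_\varphi$ of supersingular curves on the special fibre of $X$. For a one-cycle $Z$ on $(X\times Y)_L$, with closure $\overline Z$ in the product model, set
\begin{equation}\label{eq:partial}
\partial_L(Z)=\sum_{s\in S}\sum_{i=1}^{e-1}i\,\sigma(s)\,\bigl(\overline Z\cdot(D_\varphi\times Y_{s,i})\bigr)\ \in\ \cO/e\cO .
\end{equation}
This plays the role of the map from a Jacobian to its component group. Invariants of this kind, for modified diagonal cycles, are related to the $\ell$-adic Abel--Jacobi map by Shnidman and Sweeting \cite{SS}.

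For odd $m$, Section~\ref{sec:cycles} defines a special curve $Z_m\to X\times Y$. When $m$ is large in terms of $n$, it is a scheme over $E_n$, and so gives a one-cycle $Z_{m,n}$ on $(X\times Y)_{E_n}$. For $\fP\mid w$, write $\partial_\fP$ for the invariant \eqref{eq:partial} over the field $E_{n,\fP}\otimes_{E_w}L_0$.

\begin{thmx}\label{thmA}
For every $\gamma\in\Gamma$ one has
$$
\sum_{\fP\mid w}\partial_\fP(\gamma Z_{m,n})\equiv t_m\,P(\varphi,\sigma)\pmod{e_n},
$$
where
$$
t_m=\frac{(\beta-1)(\beta-q^2)\beta^{m-1}-(\beta'-1)(\beta'-q^2)\beta'^{\,m-1}}{\beta-\beta'}.
$$
For large $m$, one has $v(t_m)=v(\beta-1)<\infty$.
\end{thmx}

\subsection{Comparison with the $p$-adic cycle class}
The invariants in Theorem~\ref{thmA} have unbounded order. That order is a power of the residue characteristic, so $\ell$-adic cohomology with $\ell\neq p$ does not see it. One needs an integral $p$-adic comparison over fields of unbounded ramification.

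\begin{thmx}\label{thmB}
There is a non-zero $c\in\cO$ with the following property. Let $L/L_0$ be any totally ramified extension of $p$-power degree. If $Z$ is a one-cycle on $(X\times Y)_L$, with coefficients in $\cO$, whose class in $H^4_\et((X\times Y)_L,\cO(2))$ vanishes, then $c\,\partial_L(Z)=0$.
\end{thmx}

The proof uses only the \emph{rational} comparison between syntomic and \'etale cohomology. In codimension two the difference between the two theories is governed by a torsion-free group, so a rational vanishing statement becomes an integral one. The same use of the norue residue theorem, to prove torsion-freeness, is familiar for unramified cohomology \cite{CTV}. The use of $p$-adic nearby cycles to study algebraic cycles goes back to Bloch and Esnault \cite{BE}.

\subsection{Non-triviality of the Euler system}
Let $\sV\subset H^3_\et((X\times Y)_{\overline E},\Phi(2))$ be the Hecke eigenspace attached to $\Pi\times\Sigma$. A one-cycle $Z$ over $E_n$ has a class $\AJ(Z)\in H^1(E_n,\sV)$.

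\begin{thmx}\label{thmC}
Assume \textup{(H1)--(H3)}. For all but finitely many finite order characters $\chi$ of $\Gamma$, there are $m$ and $n$ such that the $\chi$-component of $\AJ(Z_{m,n})$ is non-zero.
\end{thmx}

If $\chi$ is ramified at $w$, twisting by $\chi$ changes the local root number at $\tau$ and no other, so $L(s,\Pi\times\Sigma\otimes\chi)$ has sign $-1$. Theorem~\ref{thmC} thus provides, for almost all $\chi$, the cycle whose existence is predicted by the conjectures of Beilinson, Bloch and Kato.

\subsubsection{Applications to Chow groups and elliptic curves}
\begin{corollary}\label{cor:rank}
Under \textup{(H1)--(H3)}, the Abel--Jacobi classes of the special cycles span a subspace of $H^1(E_n,\sV)$ of dimension at least $p^n-O(1)$. In particular, the homologically trivial part of $\CH^2((X\times Y)_{E_n})$ has rank at least $p^n-O(1)$.
\end{corollary}

\begin{proof}
The span is stable under $\Gal(E_n/E)$ and contains all but boundedly many of its characters. Homological triviality imposes boundedly many linear conditions.
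\end{proof}

For an example, let $A$ and $A'$ be modular elliptic curves over $F$, with $A$ non-CM. Suppose that $A$ has good ordinary reduction at $\tau$, that $A'$ has multiplicative reduction at $\tau$, and that both have good reduction at the other places above $p$. Then (H1) and (H2) hold for the base changes to $E$ of $\Sym^2A$ and $A'$. Hence Theorem~\ref{thmC} applies whenever $L(\Sym^2A\otimes A'/E,2)\neq0$.

The hypotheses can also be met for any given $\Pi$.

\begin{corollary}\label{cor:exist}
For every $\Pi$ as above that is unramified above $p$ and ordinary at $w$, there are infinitely many $\Sigma$ for which \textup{(H1)--(H3)}, and hence the conclusion of Theorem~\ref{thmC}, hold.
\end{corollary}

Theorem~\ref{thmC} does not settle non-triviality for every pair $(\Pi,\Sigma)$, since the Steinberg place and (H3) are essential to the method. We prove no upper bounds for Selmer groups.

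\subsection{Organization of the paper}
Section~\ref{sec:prelim} recalls the definite period and the integral models. Section~\ref{sec:cycles} constructs the curves $Z_m$ by a computation with lattices. Theorem~\ref{thmA} is proved in Section~\ref{sec:formula}, where it is reduced to sums over spheres in two Bruhat--Tits trees. Section~\ref{sec:syntomic} proves Theorem~\ref{thmB}, and Section~\ref{sec:global} deduces Theorem~\ref{thmC} and Corollary~\ref{cor:exist}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The definite period}\label{subsec:period}
By (H3) and the global Gan--Gross--Prasad theorem \cite{BPLZZ}, there are Hermitian spaces $W'$ and $V'=W'\oplus Ey$ with $\langle y,y\rangle=1$, and automorphic representations $\pi'$ of $G'=\U(V')$ and $\sigma'$ of $H'=\U(W')$ with base changes $\Pi$ and $\Sigma$, such that the $H'$-period on $\pi'\otimes\sigma'$ is non-zero. The spaces are totally positive definite and the representations are trivial at infinity. At the places above $p$ other than $\tau$, the space $W'$ has a self-dual lattice and spherical vectors are test vectors. See \cite[Lem.~8.2.1]{LTXZZ} for this form of the result.

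At $\tau$, the root number of $\Pi_w\times\Sigma_w$ is $(-\alpha)(-1)(-\alpha^{-1})=-1$. By the local Gan--Gross--Prasad theorem \cite{BP}, the plane $W'_\tau$ is anisotropic. Thus $\sigma'_\tau$ is the trivial representation of the compact group $H'(F_\tau)$. The representation $\pi'_\tau$ is unramified \cite{Rog}.

The vertices of the tree of $G'(F_\tau)$ are the lattices $\Lambda\subset V'_\tau$ with $\Lambda\subset\Lambda^\vee\subset\varpi^{-1}\Lambda$. The type of $\Lambda$ is the length of $\Lambda^\vee/\Lambda$, which is $1$ or $3$. A vertex of type $1$ has $q+1$ neighbours. A vertex of type $3$ is hyperspecial and has $q^3+1$ neighbours. Let $\mathcal V$ be the set of vertices of type $3$.

Choose an orthogonal basis $x,e_0$ of $W'_\tau$ with norms $-1,\varpi$, and put $e_\pm=y\pm x$. The group $H'(F_\tau)$ fixes the type $1$ vertex $\Lambda_y=\langle e_+,e_-,e_0\rangle$. By Witt's theorem it is transitive on the isotropic lines of $V'_\tau$, and hence on each sphere around $\Lambda_y$. The sphere of radius $2j+1$ contains $\langle\varpi^{j+1}e_+,\varpi^{-j}e_-,e_0\rangle$. Therefore
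\begin{equation}\label{eq:position}
\operatorname{dist}(\Lambda,\Lambda_y)=2j+1\quad\Longrightarrow\quad\varpi^jy\in\Lambda^\vee\smallsetminus\Lambda .
\end{equation}

Let $K_V^\tau\subset G'(\A_f^\tau)$ and $K_W^\tau\subset K_V^\tau\cap H'(\A_f^\tau)$ be sufficiently small open compact subgroups, hyperspecial at the places above $p$. Put
$$
S=H'(F)\backslash H'(\A_f^\tau)/K_W^\tau .
$$
A form $\sigma\in\sigma'$ of level $K_W^\tau$ is a function on $S$. A form $\varphi\in\pi'$ of level $K_V^\tau$ that is spherical at $\tau$ is a function on $G'(F)\backslash\bigl(\mathcal V\times G'(\A_f^\tau)/K_V^\tau\bigr)$. For $h\in S$, set
$$
s_j(h)=\sum_{\operatorname{dist}(\Lambda,\Lambda_y)=2j+1}\varphi(\Lambda,h),\qquad
P(\varphi,\sigma)=\sum_{h\in S}\sigma(h)s_0(h).
$$

\begin{lem}\label{lem:spheres}
One has $s_j=r_js_0$, where
$$
r_j=\frac{(\beta-1)\beta^j-(\beta'-1)\beta'^{\,j}}{\beta-\beta'} .
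$$
The levels and the forms can be chosen so that $P(\varphi,\sigma)\neq0$.
\end{lem}

\begin{proof}
The Hecke operator that sums over the vertices at distance $2$ acts on $\varphi$ by $\lambda=\beta+\beta'+q-1$. Summing this relation over spheres gives
$$
\lambda s_0=s_1+qs_0,\qquad \lambda s_j=s_{j+1}+(q-1)s_j+q^4s_{j-1}\quad(j\geq1).
$$
The sequence $r_j$ solves this recurrence with $r_0=1$.

The representation $\pi'$ is spanned by the $G'(F_\tau)$-translates of forms that are spherical at $\tau$. Since $\sigma$ is invariant under $H'(F_\tau)$, the period of such a translate against $\sigma$ is a multiple of $\sum_h\sigma(h)s_j(h)=r_jP(\varphi,\sigma)$ for some $j$. So $P$ is not identically zero.
\end{proof}

We fix such $\varphi$ and $\sigma$, scaled to have values in $\cO$.

\subsection{Shimura varieties}
Let $W$ be the Hermitian plane that has signature $(1,1)$ at a distinguished real place, is split at $\tau$, and is isomorphic to $W'$ at all other places. Put $V=W\oplus Ey$ and $H=\U(W)$, and identify $W\otimes\A_f^\tau$ with $W'\otimes\A_f^\tau$.

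Let $X/E$ be the Shimura surface for $\U(V)$ whose level is $K_V^\tau$ times the stabilizer of a self-dual lattice in $V_\tau$.

The tree of $H(F_\tau)$ is $(q+1)$-regular. Its vertices are the self-dual lattices (type $0$) and the $\varpi$-modular lattices (type $1$) in $W_\tau$. Let $Y_0$, $Y_1$ and $Y$ be the Shimura curves for $H$ whose levels are $K_W^\tau$ times the stabilizer of a vertex of type $0$, a vertex of type $1$, and an edge, respectively. There are projections $\pi_i\colon Y\to Y_i$ of degree $q+1$. All these varieties are projective because $F\neq\Q$.

\subsection{Integral models}\label{subsec:models}
We use the moduli schemes of \cite{RSZ}. Their generic fibres are the products of the above varieties with a finite scheme of auxiliary CM abelian varieties $A_0$, which is unramified at $p$. Fixing $A_0$ gives projective models $\cX,\cY_0,\cY_1,\cY$ over $\cO_{L_0}$, for a finite unramified extension $L_0$ of $E_w$. Let $k$ be the residue field of $L_0$. Hecke correspondences away from $p$ are finite \'etale on these models, and are compatible with the following descriptions over $\overline k$.

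\subsubsection{The surface}
The scheme $\cX$ is smooth. Its completion along the supersingular locus is
$$
G'(F)\backslash\bigl(\cN\times G'(\A_f^\tau)/K_V^\tau\bigr),
$$
where $\cN$ is the unitary Rapoport--Zink space of signature $(2,1)$. The irreducible components of $\cN_{\mathrm{red}}$ are Fermat curves $C_\Lambda$ indexed by $\Lambda\in\mathcal V$; see \cite{RZ}, \cite{VW}, \cite[\S\S2, 13]{LZ}. We define $D_\varphi$ to be the divisor on $\cX_{\overline k}$, with coefficients in $\cO$, whose pullback to the special fibre of $\cN\times\{g\}$ is $\sum_\Lambda\varphi(\Lambda,g)C_\Lambda$.

\subsubsection{The curves}
The schemes $\cY_i$ are smooth, and $\cY$ has the Deligne--Rapoport form \cite{Car}, \cite{RZ}. It is regular, the maps $\pi_i$ are finite flat, and
$$
\operatorname{div}(\varpi)=Y^0+Y^1,
$$
where $\pi_i$ maps $Y^i$ isomorphically onto the special fibre of $\cY_i$. The curves $Y^0$ and $Y^1$ cross transversally at the supersingular points, and uniformization identifies the set of these points with $S$.

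The geometric connected component containing $h\in S$ is determined by $\det h$. Since $\sigma'$ is not a character,
\begin{equation}\label{eq:harmonic}
\text{$\sigma$ has sum zero over each connected component of $\cY_{\overline k}$.}
\end{equation}

\subsubsection{Ramified base change}
Let $L/L_0$ be totally ramified of degree $e$, and let $\cY_L$ be the minimal resolution of $\cY\otimes\cO_L$. It is semistable. Number the exceptional lines above $s\in S$ so that the pullback of the divisor $Y^0$ to $\cY_L$ is
\begin{equation}\label{eq:pullback}
e\widetilde Y^0+\sum_{s}\sum_{i=1}^{e-1}i\,Y_{s,i},
\end{equation}
where $\widetilde Y^0$ is the strict transform. Put $\fX=\cX\times_{\cO_{L_0}}\cY_L$ and
$$
G_\sigma=\sum_{s,i}i\,\sigma(s)\,Y_{s,i}.
$$
Then \eqref{eq:partial} reads $\partial_L(Z)=\overline Z\cdot(D_\varphi\times G_\sigma)$ modulo $e$.

The degree of $G_\sigma$ is $0$ on $Y_{s,i}$ for $i<e-1$, and is $-e\sigma(s)$ on $Y_{s,e-1}$. By \eqref{eq:harmonic} it is $0$ on all remaining components. In particular,
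\begin{equation}\label{eq:numtriv}
\text{$e$ divides the degree of $G_\sigma$ on every component of $\cY_{L,\overline k}$.}
\end{equation}

\subsection{Hecke operators and the Abel--Jacobi map}\label{subsec:hecke}
Let $\TT$ be the tensor product of the spherical Hecke algebras over $\cO$ of $\U(V)\times\U(W)$ at the split places outside a large finite set. The transpose of $T\in\TT$ acts on $D_\varphi\times G_\sigma$ by a scalar $\ba(T)$. By the projection formula,
\begin{equation}\label{eq:equivariance}
\partial_L(TZ)=\ba(T)\,\partial_L(Z).
\end{equation}
The character $\ba$ is the Hecke character of $\Pi\times\Sigma$, or of its contragredient, according to one's conventions. The choice plays no role below.

Put $\sH^b=H^b_\et((X\times Y)_{\overline E},\cO(2))$, and let $\sV$ be the $\ba$-eigenspace of $\sH^3\otimes\Phi$. By Matsushima's formula, $\TT$ acts semisimply on each $\sH^b\otimes\Phi$. The representations that contribute to the cohomology of $X$ or $Y$ outside the middle degree are non-tempered at almost all places \cite{Rog}, whereas $\Pi$ and $\Sigma$ are tempered. So $\ba$ does not occur in $\sH^b\otimes\Phi$ for $b\neq3$. Nor does it occur in the cohomology of $X\times Y_0$, by strong multiplicity one, because $\Sigma_w$ is ramified.

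We can therefore fix $t\in\TT$ such that:
\begin{itemize}
\item $\ba(t)\neq0$;
\item $t$ kills $\sH^b$ for $b\neq3$, and kills $H^*_\et((X\times Y_0)_{\overline E},\cO)$;
\item $t\sH^3$ is torsion-free, and is a lattice in $\sV$.
\end{itemize}
Let $Z$ be a one-cycle over a number field $E'\supset E$. The class of $tZ$ in continuous \'etale cohomology is geometrically trivial, so the Hochschild--Serre spectral sequence gives it an image in $H^1(E',\sV)$. We define $\AJ(Z)$ to be $\ba(t)^{-1}$ times this image.

\section{Special Curves of Large Conductor}\label{sec:cycles}

\subsection{Orbits on lattices and paths}
The stabilizer of a self-dual lattice in $V_\tau$ is transitive on its primitive vectors of a given norm. Hence the $H(F_\tau)$-orbits of self-dual lattices are classified by the integer $m\geq0$ for which $\varpi^my$ is a primitive vector.

Choose an orthogonal basis $w_1,w_2$ of $W_\tau$ with norms $1,-1$, and let $M=\langle w_1,w_2\rangle$. The $m$-th orbit contains
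$$
\mathcal L_m=\langle w_1,\ \varpi^mw_2,\ \varpi^{-m}(y+w_2)\rangle .
$$
Let $K_m^\flat\subset H(F_\tau)$ be the stabilizer of $\mathcal L_m$. Paths in a tree are always taken without backtracking.

\begin{lem}\label{lem:conductor}
For $m\geq1$, the group $K_m^\flat$ fixes $M$ and acts transitively on the paths of length $m$ that start at $M$. The stabilizer $K_m\subset K_m^\flat$ of such a path satisfies $\det K_m\subset1+\varpi^m\cO_{E_w}$.
\end{lem}

\begin{proof}
An element $h\in K_m^\flat$ preserves $\mathcal L_m\cap W_\tau=\langle w_1,\varpi^mw_2\rangle$, and $\varpi^{-m}(hw_2-w_2)$ lies in this lattice. So $h$ preserves $M$ and fixes $w_2$ modulo $\varpi^mM$. Being unitary, $h$ is congruent modulo $\varpi^m$ to $\operatorname{diag}(u,1)$ with $u\bar u=1$. Conversely, all these diagonal matrices lie in $K_m^\flat$.

Paths of length $m$ from $M$ correspond to isotropic lines in $M/\varpi^mM$. These are the lines spanned by $\zeta w_1+w_2$ with $\zeta\bar\zeta\equiv1\pmod{\varpi^m}$, and $h$ acts on them by $\zeta\mapsto u\zeta$. Both claims follow.
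\end{proof}

\subsection{The cycles and their fields of definition}
Let $Z_m^\flat=\Sh_{K_m^\flat K_W^\tau}(H)$ and $Z_m=\Sh_{K_mK_W^\tau}(H)$. The lattices $\mathcal L_m$ and $M$ define a map $Z_m^\flat\to X\times Y_0$. The lattice $\mathcal L_m$ and the last edge of the path define a map
$$
f=(f_X,f_Y)\colon Z_m\longrightarrow X\times Y .
$$
The images of the geometric components of $Z_m$ are special cycles in the sense of \cite{Jet}, \cite{BBJ}.

Let $\mathbf T^1$ be the norm one torus of $E/F$. By class field theory and the map $x\mapsto\bar x/x$, the group $\Gamma$ is a quotient of $\mathbf T^1(\A_f)/\mathbf T^1(F)$. The maximal compact subgroups away from $\tau$ map trivially. The image of $\mathbf T^1(F_\tau)$ is both the decomposition group and the inertia group at $w$. So each field $E_{n,\fP}\otimes_{E_w}L_0$ is totally ramified of degree $e_n$ over $L_0$.

Suppose that $m$ is so large that the elements of $\mathbf T^1(F_\tau)$ congruent to $1$ modulo $\varpi^m$ act trivially on $E_n$. By Lemma~\ref{lem:conductor} and Shimura reciprocity, the determinant gives a morphism $Z_m\to\operatorname{Spec}E_n$. We let $Z_{m,n}$ be the push-forward of $Z_m$ to $(X\times Y)_{E_n}$. Its Galois conjugates come from the same curve, with the morphism to $\operatorname{Spec}E_n$ composed with an automorphism.

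\begin{lem}\label{lem:trace}
The component of $\AJ(Z_{m,n})$ at the trivial character is zero.
\end{lem}

\begin{proof}
The sum of the conjugates of $Z_{m,n}$ is the base change of the cycle $f_*[Z_m]$ on $X\times Y$. Let $R\to Y_0$ be the Shimura curve that classifies paths of length $m$. It maps to $Y$ by the last edge. By Lemma~\ref{lem:conductor}, $Z_m=Z_m^\flat\times_{Y_0}R$. So $f_*[Z_m]$ is the image of a cycle on $X\times Y_0$ under a correspondence that commutes with $\TT$. By the Hochschild--Serre spectral sequence, a power of $t$ kills $H^4_\et(X\times Y_0,\cO(2))$.
\end{proof}

\section{The Period Formula}\label{sec:formula}

In this section $m$ is odd, and all schemes are base changed to the completed maximal unramified extension $\breve L_0$ of $L_0$.

\subsection{Kudla--Rapoport divisors}
We recall three facts from \cite{KR1}, \cite{KR2} and \cite[\S\S6.2, 13]{LZ}.

\subsubsection{Local divisors}
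A non-zero vector $x\in V'_\tau$ of integral norm defines a relative Cartier divisor $\cN(x)\subset\cN$. For $\Lambda\in\mathcal V$, its degree on $C_\Lambda$ is given by \cite[Lem.~6.2.1]{LZ}:
\begin{equation}\label{eq:LZ}
\cN(x)\cdot C_\Lambda=\begin{cases}1-q^2&x\in\Lambda,\\ 1&x\in\Lambda^\vee\smallsetminus\Lambda,\\ 0&x\notin\Lambda^\vee.\end{cases}
\end{equation}

\subsubsection{Global divisors}
Let $\mathcal Z(m)\to\cX$ be the Kudla--Rapoport cycle attached to $\varpi^my$. It classifies homomorphisms of norm $\varpi^{2m}$ from $A_0$ to the universal abelian scheme, together with a $K_W^\tau$-orbit of level structures carrying the homomorphism to $\varpi^my$. It is finite over $\cX$ and flat over the base. Its generic fibre is $\bigsqcup_{j\leq m}Z_j^\flat$, with one piece for each orbit of self-dual lattices containing $\varpi^my$. Its completion along the supersingular locus is
\begin{equation}\label{eq:unif}
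H'(F)\backslash\bigl(\cN(\varpi^my)\times H'(\A_f^\tau)/K_W^\tau\bigr)=\bigsqcup_{h\in S}\cN(\varpi^my).
\end{equation}

\subsubsection{Compatibility with the curve}\label{subsub:compat}
At a point of $Z_m$, the abelian variety classified by $X$ is isogenous to the product of $A_0$ and the one classified by $Y$, compatibly with the level structures away from $\tau$. So the point has supersingular reduction on $X$ if and only if it does on $Y$. In that case it reduces on $Y$ to the point $h\in S$ that indexes its piece in \eqref{eq:unif}. In particular, this point of $S$ does not depend on the path.

\subsection{An integral lift of the invariant}
Let $\cC$ be a normal projective flat model of $Z_m$ over $\cO_{\breve L_0}$ such that $f$ extends to a map $\cC\to\cX\times\cY$. Let $B$ be an irreducible component of its special fibre. By \S\ref{subsub:compat}, the zero-cycle class $f_X^*D_\varphi\cap[B]$ is supported on the disjoint union of the sets $f_Y^{-1}(s)$, for $s\in S$. Let $d_s(B)\in\cO$ be the degree of the part above $s$, and put
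$$
I_m=\sum_{s\in S}\sigma(s)\sum_B\ord_B(f_Y^*Y^0)\,d_s(B)\ \in\ \cO .
$$
By the projection formula, $I_m$ does not depend on $\cC$. Its definition does not involve the morphism $Z_m\to\operatorname{Spec}E_n$.

\begin{lem}\label{lem:lift}
For every $\gamma\in\Gamma$, one has $\sum_\fP\partial_\fP(\gamma Z_{m,n})\equiv I_m\pmod{e_n}$.
\end{lem}

\begin{proof}
The morphism to $\operatorname{Spec}E_n$ that defines $\gamma Z_{m,n}$ decomposes $Z_m$ into curves indexed by the places $\fP$. Each is a scheme over a totally ramified extension $L/\breve L_0$ of degree $e=e_n$. Choose $\cC$ so that each piece maps to the corresponding model $\fX$. The left-hand side is then the class of
$$
\sum_B\ord_B(f_Y^*G_\sigma)\,\deg(f_X^*D_\varphi|_B).
$$
We compare this sum with $I_m$ one component at a time.

Suppose that $B$ is contracted to a point $s\in S$ of $\cY$. Then $\deg(f_X^*D_\varphi|_B)=d_s(B)$, and $d_{s'}(B)=0$ for $s'\neq s$. By \eqref{eq:pullback},
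$$
\ord_B(f_Y^*G_\sigma)\equiv\sigma(s)\ord_B(f_Y^*Y^0)\pmod e .
$$

Otherwise the generic point of $B$ maps to the smooth locus of $\cY$. Then $\ord_B(f_Y^*G_\sigma)=0$, and $\ord_B(f_Y^*Y^0)$ is either $0$ or $\ord_B(\varpi)$. The latter is divisible by $e$, because $B$ lies on an $\cO_L$-scheme.
\end{proof}

\subsection{Summing over paths}
Let $\Omega$ be an algebraically closed valued field extending $\breve L_0$. A point $\eta\in Y(\Omega)$ extends to the valuation ring. Let $\pos_i(\eta)$ be the valuation at $\eta$ of a local equation of $Y^i$. Since $Y^0+Y^1=\operatorname{div}(\varpi)$ and $\pi_{i*}Y^i=\operatorname{div}(\varpi)$, we have
\begin{equation}\label{eq:pos}
\pos_0+\pos_1=1,\qquad\sum_{\eta\in\pi_i^{-1}(\xi)}\pos_i(\eta)=1\quad\text{for }\xi\in Y_i(\Omega).
\end{equation}

\begin{lem}\label{lem:paths}
For $\xi\in Z_m^\flat(\Omega)$, the sum of $\pos_0\circ f_Y$ over the fibre of $Z_m\to Z_m^\flat$ at $\xi$ equals $1$.
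\end{lem}

\begin{proof}
Lift $\xi$ to infinite level at $\tau$. This assigns a point of $Y(\Omega)$ to each edge of the tree of $H(F_\tau)$, and the edges at a vertex of type $i$ form a fibre of $\pi_i$. Give an edge, oriented away from a vertex of type $i$, the weight $\pos_i$.

By \eqref{eq:pos}, the edges leaving a vertex have total weight $1$, and so do the two orientations of an edge. Hence the weight of an oriented edge is the sum of the weights of its $q$ continuations. By induction, the last edges of the paths of length $m$ from $M$ have total weight $1$. These paths form the fibre at $\xi$, by Lemma~\ref{lem:conductor}. Since $m$ is odd, their last edges start at vertices of type $0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
Let $\cC^\flat$ be the normalization of the closure of $Z_m^\flat$ in $\mathcal Z(m)$, and choose $\cC$ to dominate it. Apply Lemma~\ref{lem:paths} to the valuations of the function fields of $Z_m^\flat$ given by the components of the special fibre of $\cC^\flat$. This shows that the push-forward of the divisor $f_Y^*Y^0$ to $\cC^\flat$ is $\operatorname{div}(\varpi)$.

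By the projection formula and \S\ref{subsub:compat}, it follows that $I_m=\sum_h\sigma(h)J_m(h)$, where $J_m(h)$ is the part above $h\in S$ of the intersection number of $D_\varphi$ with the special fibre of $\cC^\flat$.

Define $J_j(h)$ in the same way for every $j\geq0$, using $Z_j^\flat$. Since $\mathcal Z(m)$ is flat, \eqref{eq:unif}, \eqref{eq:LZ} and \eqref{eq:position} give
$$
\sum_{j\leq m}J_j(h)=\sum_{\Lambda\in\mathcal V}\varphi(\Lambda,h)\,\bigl(\cN(\varpi^my)\cdot C_\Lambda\bigr)=s_m(h)+(1-q^2)\sum_{j<m}s_j(h).
$$
This identity holds for $m$ of either parity. Subtracting the identity for $m-1$ yields
$$
J_m(h)=s_m(h)-q^2s_{m-1}(h).
$$
By Lemma~\ref{lem:spheres},
$$
I_m=(r_m-q^2r_{m-1})\,P(\varphi,\sigma)=t_m\,P(\varphi,\sigma),
$$
and Lemma~\ref{lem:lift} gives the congruence.

Finally, $\beta\neq1$, because its complex absolute value is $q^2$. The numbers $\beta$, $\beta-q^2$ and $\beta-\beta'$ are $p$-adic units, while $v(\beta')>0$. So $v(t_m)=v(\beta-1)$ for large $m$.\qed

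\section{Comparison with the $p$-adic Cycle Class}\label{sec:syntomic}

Let $L/L_0$ be totally ramified of degree $e=p^N>1$, with uniformizer $\pi_L$. The scheme $\fX$ is projective and strictly semistable over $\cO_L$, of relative dimension $3$. Let $i$ and $j$ be the inclusions of its special and generic fibres. On the \'etale site of $\fX_k$, put
$$
\Psi_\nu=i^*Rj_*\mu_{p^\nu}^{\otimes2},\qquad \cM^r_\nu=i^*R^rj_*\mu_{p^\nu}^{\otimes r}.
$$
Define
$$
H^b_\syn=H^b\bigl(R\varprojlim\nolimits_\nu R\Gamma(\fX_k,\tau_{\leq2}\Psi_\nu)\bigr)\otimes_{\Z_p}\cO .
$$
By proper base change, the same formula without the truncation gives $H^b_\et:=H^b_\et((X\times Y)_L,\cO(2))$. The algebra $\TT$ acts on these groups through finite \'etale correspondences.

\subsection{Results from $p$-adic Hodge theory}
We use the following known facts.

\subsubsection{Symbols and residues}\label{subsub:symbols}
The sheaf $\cM^r_\nu$ is generated locally by symbols $\{x_1,\dots,x_r\}$ with $x_l\in i^*j_*\mathbb G_m$; see \cite{BK}, \cite{Hyo}.

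Let $\mathcal W$ be the logarithmic Hodge--Witt sheaf of degree $3$ and level $N$ on $\fX_{\overline k}$, denoted $\nu^3$ in \cite{Sato}. It is a subsheaf of the sum of the sheaves $W_N\Omega^3_{\log}$ of the generic points. The tame symbols at the generic points define a map $\res\colon\cM^4_N\to\mathcal W$. There is a trace $\Tr\colon H^3(\fX_{\overline k},\mathcal W)\to\Z/p^N$ that sends the class of a closed point to $1$. See \cite[\S\S2--3]{Sato}.

\subsubsection{Rational comparison}\label{subsub:NN}
By Tsuji \cite{Tsu} and Colmez--Nizio\l{} \cite{CN}, $H^b_\syn\otimes\Phi$ is the log-syntomic cohomology of $\fX$ with twist $2$. By Nekov\'a\v r--Nizio\l{} \cite[Thm.~A]{NN}, there is a functorial spectral sequence
$$
H^l_{\mathrm{st}}(L,\sH^b\otimes\Phi)\Longrightarrow H^{l+b}_\syn\otimes\Phi\qquad(l=0,1,2),
$$
which maps to the Hochschild--Serre spectral sequence for $H^*_\et\otimes\Phi$. Here $H^0_{\mathrm{st}}=H^0$, and $H^1_{\mathrm{st}}\to H^1$ is injective. For the agreement of the period maps involved, see \cite{Niz}.

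\subsection{A uniform annihilator}
\begin{lem}\label{lem:kernel}
The operator $t^6$ kills the kernel of $H^4_\syn\to H^4_\et$.
\end{lem}

\begin{proof}
The cone of $\tau_{\leq2}\Psi_\nu\to\Psi_\nu$ lies in degrees at least $3$. So there is an exact sequence
$$
H^3_\syn\to H^3_\et\to U\to H^4_\syn\to H^4_\et,\qquad U=\varprojlim\nolimits_\nu H^0\bigl(\fX_k,\mathcal H^3(\Psi_\nu)\bigr)\otimes\cO .
$$

We first show that $U$ is torsion-free. By \S\ref{subsub:symbols}, the map $\cM^2_{\nu+1}\to\cM^2_1$ is surjective. The sequence
$$
0\to\mu_{p^\nu}^{\otimes2}\to\mu_{p^{\nu+1}}^{\otimes2}\to\mu_p^{\otimes2}\to0
$$
therefore gives an injection $\mathcal H^3(\Psi_\nu)\to\mathcal H^3(\Psi_{\nu+1})$. For a compatible system of sections $(x_\nu)$, this injection sends $x_\nu$ to $px_{\nu+1}$. So $px=0$ implies $x=0$.

Next, invert $p$ and $t$. Only the row $b=3$ survives in the spectral sequences of \S\ref{subsub:NN}. The map $H^3_\syn\to H^3_\et$ becomes an isomorphism, and $H^4_\syn\to H^4_\et$ becomes injective. Hence $t$ is nilpotent on the finite-dimensional space $U\otimes\Phi$.

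The two spectral sequences give $U\otimes\Phi$ a $t$-stable filtration with six graded pieces. Each piece is a subquotient of some $H^l(L,\sH^b\otimes\Phi)$ or $H^l_{\mathrm{st}}(L,\sH^b\otimes\Phi)$. The operator $t$ is semisimple on these spaces, so it is zero on each piece. Thus $t^6$ kills $U\otimes\Phi$. Since $U$ is torsion-free, $t^6$ kills $U$.
\end{proof}

\subsection{The invariant as a syntomic functional}
\begin{lem}\label{lem:functional}
There is an $\cO$-linear map $\delta\colon H^4_\syn\to\cO/e\cO$ with the following property. The \'etale class of every one-cycle $Z$ on $(X\times Y)_L$ has a lift $z\in H^4_\syn$ such that
$$
\delta(Tz)=\ba(T)\,\partial_L(Z)\qquad\text{for all }T\in\TT .
$$
\end{lem}

\begin{proof}
Write $\varphi$ as an $\cO$-linear combination of integer-valued functions. Write $\sigma$ as a combination of integer-valued functions that satisfy \eqref{eq:harmonic}. For each pair of such functions, with divisors $D$ and $G$, we construct a functional $\delta_{D,G}$. We then let $\delta$ be the corresponding combination.

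\emph{The functional.} On the geometric special fibre of $\cY_L$, let $\mathcal U$ be the quotient of $i^*j_*\mathbb G_m$ by $1+\pi_L\cO_{\cY_L}$. Taking divisors gives an exact sequence
$$
0\to\mathbb G_m/p^N\to\mathcal U/p^N\to\bigoplus_B(\Z/p^N)_B\to0,
$$
where $B$ runs over the irreducible components. The coboundary of $G$ is the class in $H^1(\mathbb G_m/p^N)$ of the restriction of the line bundle $\cO(G)$. By \eqref{eq:numtriv} and the divisibility of $\operatorname{Pic}^0(\cY_{L,\overline k})$, this restriction is a $p^N$-th power. So $G$ lifts to a global section $u$ of $\mathcal U/p^N$. Pull $u$ back to $\fX_{\overline k}$, and let $[D]\in H^1(\fX_{\overline k},\mathbb G_m)$ be the pullback of the class of $D$.

A tame symbol vanishes if one of its entries is congruent to $1$ modulo $\pi_L$. So lifting the last two entries and applying $\res$ gives a well-defined pairing of sheaves on $\fX_{\overline k}$,
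$$
\cM^2_N\otimes\mathbb G_m\otimes\mathcal U/p^N\longrightarrow\mathcal W .
$$
An element $z\in H^4_\syn$ has an image $\bar z\in H^2(\fX_{\overline k},\cM^2_N)\otimes\cO$. We set
$$
\delta_{D,G}(z)=\pm\Tr\bigl(\bar z\cup[D]\cup u\bigr),
$$
with the universal sign for which \eqref{eq:evaluate} below holds.

\emph{The lift.} By linearity we may take $Z$ to be an integral curve. Let $\mathcal F=[\cO_{\overline Z}]\in K_0(\fX)$. Since $\fX$ is regular and projective, $\mathcal F$ is pulled back from a product $\mathcal G$ of Grassmannians over $\cO_L$.

On the smooth scheme $\mathcal G$, a class in $\CH^2$ has a motivic cycle class with values in $\tau_{\leq2}Rj_*\mu_{p^\nu}^{\otimes2}$, compatibly in $\nu$ \cite{Gei}. Its image in $H^2(\cM^2_\nu)$ is the symbol of the corresponding class in $H^2(\mathcal G,\mathcal K_2)$. Pulling back $-c_2$ gives an element $z\in H^4_\syn$ such that $\bar z$ comes from $-c_2(\mathcal F)\in H^2(\fX,\mathcal K_2)$. On the generic fibre $-c_2(\cO_Z)=[Z]$, so $z$ lifts the \'etale class of $Z$.

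\emph{The value.} If $x_1,x_2,x_3$ are units on $\fX$, then on the component $\cX_{\overline k}\times B$ one has
$$
\res\{x_1,x_2,x_3,u\}=\pm\ord_B(G)\,\dlog x_1\wedge\dlog x_2\wedge\dlog x_3 .
$$
The class $\bar z\cup[D]$ comes from the sheaf of symbols in units. Therefore
\begin{equation}\label{eq:evaluate}
\delta_{D,G}(z)=\sum_B\ord_B(G)\,\deg\bigl(-c_2(\mathcal F)|_{\cX_{\overline k}\times B}\cdot D\bigr)=\overline Z\cdot(D\times G).
\end{equation}
The second equality holds because $\mathcal F$ restricts on $\cX_{\overline k}\times B$ to the class of the structure sheaf of the one-dimensional scheme $\overline Z\cap(\cX_{\overline k}\times B)$.

\emph{Hecke operators.} Let $T=g_{2*}g_1^*$ be a double coset operator, with $g_1,g_2\colon\fX'\to\fX$ finite \'etale. By the projection formula, $\delta_{D,G}(Tz)$ is the value at $g_1^*z$ of the functional on $\fX'$ defined by $g_2^*D$ and $g_2^*u$. The class $g_1^*z$ comes from $-c_2(g_1^*\mathcal F)$. So \eqref{eq:evaluate}, applied on $\fX'$, gives
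$$
\delta_{D,G}(Tz)=g_1^*\overline Z\cdot g_2^*(D\times G)=T\overline Z\cdot(D\times G).
$$
Taking linear combinations, $\delta(Tz)=\partial_L(TZ)$ for all $T\in\TT$. Now apply \eqref{eq:equivariance}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
There is nothing to prove if $e=1$. Otherwise, let $z$ be the lift given by Lemma~\ref{lem:functional}. It maps to zero in $H^4_\et$, so $t^6z=0$ by Lemma~\ref{lem:kernel}. Hence
$$
\ba(t)^6\,\partial_L(Z)=\delta(t^6z)=0 .
$$
The constant $c=\ba(t)^6$ does not depend on $L$.\qed

\section{Non-triviality of Special Cycles}\label{sec:global}

\subsection{From rational to integral vanishing}
\begin{lem}\label{lem:integral}
There is $t'\in\TT$, with $\ba(t')\neq0$ and independent of $n$, with the following property. If $Z$ is a one-cycle over $E_n$ with coefficients in $\cO$ and $\AJ(Z)=0$, then $t'Z$ has class zero in $H^4_\et((X\times Y)_{E_n},\cO(2))$.
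\end{lem}

\begin{proof}
Let $\mathscr T=t\sH^3$, a lattice in $\sV$. A place of $E$ of good reduction that is inert over $F$ and prime to $p$ splits completely in $E_\infty$. Its Frobenius has weight $-1$ on $\sV$. Hence $H^0(E_\infty,\sV)=0$, and $H^0(E_\infty,\sV/\mathscr T)$ is finite, of exponent $p^b$, say. So $p^b$ kills the torsion of $H^1(E_n,\mathscr T)$ for every $n$.

Let $x$ be the class of $Z$, and let $\mathrm{Fil}^\bullet$ be the Hochschild--Serre filtration. Since $t$ kills $\sH^4$, we have $tx\in\mathrm{Fil}^1$. Let $\xi\in H^1(E_n,\sH^3)$ be its image. The image of $\xi$ under $t\colon\sH^3\to\mathscr T$ is torsion, because $\AJ(Z)=0$. So $p^bt^2x\in\mathrm{Fil}^2$. The three graded pieces of $\mathrm{Fil}^2$ are killed by $t$. We may take $t'=p^bt^5$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
Let $\Xi$ be the set of finite order characters $\chi$ of $\Gamma$ such that the $\chi$-component of $\AJ(Z_{m,n})$ vanishes for all $m$ and $n$ for which it is defined. This set is stable under $\Gal(\overline\Q_p/\Phi)$. It contains the trivial character by Lemma~\ref{lem:trace}. We must show that it is finite.

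Fix $n\geq a$ and a topological generator $\gamma$ of $\Gamma$. Choose an odd $m$ so large that $Z_{m,n}$ is defined and $v(t_m)=v(\beta-1)$. Let $\Xi_n$ be the set of characters in $\Xi$ that factor through $\Gal(E_n/E)$, and put
$$
Q(x)=\prod_{\chi\notin\Xi_n}\bigl(x-\chi(\gamma)\bigr)\in\cO[x],
$$
where $\chi$ runs over characters of $\Gal(E_n/E)$. By the definition of $\Xi$, we have $\AJ(Q(\gamma)Z_{m,n})=0$.

By Lemma~\ref{lem:integral}, the cycle $t'Q(\gamma)Z_{m,n}$ has class zero over $E_n$, and hence over each field $E_{n,\fP}\otimes_{E_w}L_0$. Apply Theorem~\ref{thmB} at each $\fP$, and add the results using \eqref{eq:equivariance} and Theorem~\ref{thmA}. This gives
\begin{equation}\label{eq:final}
c\,\ba(t')\,Q(1)\,t_m\,P(\varphi,\sigma)\equiv0\pmod{p^{n-a}} .
\end{equation}

The product of $1-\chi(\gamma)$ over all non-trivial characters of $\Gal(E_n/E)$ is $p^n$. Since $\Xi_n$ contains the trivial character,
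$$
v(Q(1))=n-\sum_{\chi\in\Xi_n,\ \chi\neq1}v(1-\chi(\gamma)).
$$
So \eqref{eq:final} implies
$$
\sum_{\chi\in\Xi_n,\ \chi\neq1}v(1-\chi(\gamma))\ \leq\ a+v\bigl(c\,\ba(t')\,(\beta-1)\,P(\varphi,\sigma)\bigr).
$$
The right-hand side is finite, because $P(\varphi,\sigma)\neq0$, and it does not depend on $n$.

The product of $1-\chi(\gamma)$ over one $\Gal(\overline\Q_p/\Phi)$-orbit of non-trivial characters is a non-unit of $\cO$. Each orbit therefore contributes at least $1/[\Phi:\Q_p]$ to the left-hand side. Letting $n\to\infty$, we see that $\Xi$ is a finite union of orbits, and so is finite.\qed

\subsection{Proof of Corollary~\ref{cor:exist}}
We use the restriction principle of Burger and Sarnak. Choose a totally positive definite plane $W'$ that is anisotropic at $\tau$ and split at the other places above $p$. Put $V'=W'\oplus Ey$. By \cite{Rog}, $\Pi$ descends to an automorphic representation $\pi'$ of $G'=\U(V')$ that is trivial at infinity.

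Fix a split place $v_1\nmid p$ and a supercuspidal Bernstein component $\mathfrak s$ of $H'(F_{v_1})=\GL_2(F_{v_1})$. We choose a non-zero pure tensor in $\pi'$ as follows.
\begin{itemize}
\item At $v_1$, take a vector in the $\mathfrak s$-part of $\pi'_{v_1}|_{\GL_2}$. This part is non-zero, because $\pi'_{v_1}$ is generic, so that its restriction contains the Gelfand--Graev representation.
\item At $\tau$, take the $H'(F_\tau)$-invariant vector given by summing the spherical vectors at the neighbours of $\Lambda_y$. If it were zero, all its translates would vanish, and this would force $\lambda=-(q^3+1)$, contrary to (H2).
\item At the other places above $p$, take spherical vectors.
\end{itemize}
By weak approximation, a translate of this form by an element with trivial components at these places is non-zero at the identity. Its restriction to $H'$ is then non-zero, so it has non-zero period against some automorphic representation $\sigma'$.

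By construction, $\sigma'$ is trivial at $\tau$ and at infinity, and unramified at the other places above $p$. At $v_1$ it is supercuspidal, in the component dual to $\mathfrak s$. Its base change $\Sigma$ is therefore cuspidal and satisfies (H1). It satisfies (H3) by \cite{BPLZZ}. Varying $\mathfrak s$ gives infinitely many $\Sigma$.\qed

\end{document}
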